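\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\ZZ{{\mathbb Z}}
\def\rst{{\rm rist}}
\def\Aut{{\rm Aut}}
\def\Alt{{\rm Alt}}
\def\Sym{{\rm Sym}}
\def\SL{{\rm SL}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\wt{\widetilde}

\begin{document}
\title{\Large\bf On the commensurability problem for branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether two finite automata generate isomorphic, or abstractly commensurable, groups, even when both groups are known to be just infinite branch groups with the same profinite completion. We also show that classifying finitely generated just infinite branch groups up to commensurability would classify all infinite finitely generated residually finite groups up to isomorphism. For any branch group $G$, the integers $n$ such that $G^n$ is commensurable with $G$ form an arithmetic progression, and the difference of this progression cannot be computed.
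\end{abstract}

\section{Introduction}
Branch groups form one of the three classes into which the study of just infinite groups divides. They are very rigid: an isomorphism between subgroups of finite index in two branch groups is always induced by a homeomorphism between the boundaries of the trees on which they act. Moreover the best known examples are specified by finite automata. One might therefore hope to classify such groups up to abstract commensurability, or at least to recognize effectively when two of them are commensurable. Theorems \ref{main} and \ref{universal} below show that neither hope can be fulfilled in general.

Let $Y_0,Y_1,\dots$ be finite sets with at least two elements. The words $y_0\dots y_{n-1}$ with $y_i\in Y_i$ form the $n$th {\em layer} $L_n$ of a rooted tree $T$. The tree is {\em $d$-ary} if all the sets $Y_i$ are equal and have $d$ elements. For $G\leq\Aut(T)$, the {\em rigid stabilizer} $\rst_G(v)$ of a vertex $v$ consists of the elements that move only descendants of $v$, and $\rst_G(n)$ is the product of the groups $\rst_G(v)$ with $v\in L_n$. We call $G$ a {\em branch group} if, for all $n$, it is transitive on $L_n$ and $\rst_G(n)$ has finite index. An infinite group is {\em just infinite} if its proper quotients are finite. Two groups are {\em commensurable} if a subgroup of finite index in one is isomorphic to a subgroup of finite index in the other.

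The {\em section} $g|_v$ of an automorphism $g$ at a vertex $v$ is defined by $(vw)g=(vg)(w\,g|_v)$. An automorphism of a $d$-ary tree is {\em finite-state} if it has only finitely many sections; it is then described by a finite automaton.

From their description of the normal subgroups of subgroups of finite index in branch groups, Garrido and Wilson obtained the following obstruction to commensurability \cite[Section 3]{GW}.

\begin{thm}\label{GW}
Let $p$ be a prime, and consider branch groups on the $p$-ary tree that induce $p$-groups on all layers. If a direct product of $m$ such groups is commensurable with a direct product of $n$ such groups, then $m\equiv n \pmod{p-1}$.
\end{thm}

Our main result shows that no list of computable invariants of branch groups can be complete.

\begin{thm}\label{main}
There is an algorithm that produces, for each $i\geq0$, a finite set of finite-state automorphisms of the $9$-ary tree, generating a group $G_i$, such that the following hold.
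\begin{enumerate}
\item[\rm(a)] Each $G_i$ is a just infinite branch group. It is contained in $G_0$, and the inclusion induces an isomorphism of profinite completions.
\item[\rm(b)] If $G_i\neq G_0$, then $G_i^m$ and $G_0^n$ are not commensurable for any $m,n\geq1$.
\item[\rm(c)] The set of all $i$ with $G_i=G_0$ is not recursive.
\end{enumerate}
In particular, neither isomorphism nor commensurability with the single group $G_0$ can be decided.
\end{thm}

If letters are read three at a time, then each $G_i$ contains the sections of its elements, and the stabilizer of the first layer is the direct product of $9^3$ copies of $G_i$. Thus $G_i$ is a regular branch group generated by the states of a finite automaton.

Without the restriction to automata we can say more.

\begin{thm}\label{universal}
To each infinite finitely generated residually finite group $\Lambda$ one can associate explicitly a finitely generated just infinite branch group $B(\Lambda)$, in such a way that the following are equivalent\/$:$
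\begin{enumerate}
\item[\rm(i)] $\Lambda$ and $\wt\Lambda$ are isomorphic\/$;$
\item[\rm(ii)] $B(\Lambda)$ and $B(\wt\Lambda)$ are isomorphic\/$;$
\item[\rm(iii)] $B(\Lambda)$ and $B(\wt\Lambda)$ are commensurable.
\end{enumerate}
\end{thm}

Theorem \ref{GW} was prompted by the question of which direct powers of a branch group $G$ are commensurable with $G$. We return to this question in Section \ref{application}. For every branch group the answer is governed by a single integer, and we show that this integer cannot be computed from an automaton generating $G$.

Decision problems for groups given by automata were raised in \cite{GNS}. \v Suni\'c and Ventura \cite{SV} showed that the conjugacy problem can be unsolvable in such groups. Like us, they used the affine automata of Brunner and Sidki \cite{BS} and the fibre products of Mihailova \cite{Mih}, but their groups are linear and so are not branch groups. Bishop and Schesler \cite{BiS} constructed a branch group with unsolvable conjugacy problem. Our method of building branch groups from perfect groups is that of P.~M. Neumann \cite{Neu} and Segal \cite{Seg}; Kionke and Schesler \cite{KS} used it to embed residually finite groups in branch groups. Commensurations of branch groups were studied through the boundary action by R\"over \cite{Rov}, and non-isomorphic branch groups with the same profinite completion appear in work of Nekrashevych \cite{Nek}. What we add is a way of storing a prescribed group in the germs at one point of the boundary so that it survives passage to subgroups of finite index.

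We point out two limits of these results. Our groups are not contracting, so the decision problems are not settled here for contracting groups. Also, we prove nothing about quasi-isometry.

\section{Preliminaries and proofs of Theorems \ref{main} and \ref{universal}}

\noindent{\bf Notation.} \ Groups act on the right, so that $(gh)|_v=g|_v\,h|_{vg}$. We write $T^{(n)}$ for the tree with alphabets $Y_n,Y_{n+1},\dots$. If $v\in L_n$ and $g\in\Aut(T^{(n)})$, then $v*g$ is the automorphism that has section $g$ at $v$ and moves only descendants of $v$. Permutations of $Y_0$ are regarded as automorphisms of $T$ that change only the first letter. For $H\leq\Aut(T^{(1)})$, the group generated by $\Alt(Y_0)$ and the subgroups $y*H$ is the wreath product $H\wr\Alt(Y_0)$. We use the notation $y*h$ in abstract wreath products too.

A {\em ray} is an infinite word $\eta$, and $\eta_n$ is its prefix of length $n$. The rays form the Cantor set $\partial T$. The rays with a given prefix of length $n$ form a {\em cone of level $n$}. If $G\leq\Aut(T)$, then $G^m$ acts on the disjoint union $m\partial T$ of $m$ copies of $\partial T$. For a group $H$ of homeomorphisms and an open set $U$, we write $H_U$ for the subgroup of elements acting trivially outside $U$. The {\em group of germs} of $H$ at a point is the stabilizer of the point modulo the subgroup of elements acting trivially near it. \medskip

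We first record the rigidity mentioned in the Introduction.

\begin{rem}\label{rubin}
Call a group $H$ of homeomorphisms of a Cantor set {\em locally dense} if, for every open set $U$ and every $\eta\in U$, the closure of the $H_U$-orbit of $\eta$ contains a neighbourhood of $\eta$. Rubin's theorem \cite{Rub} (see also \cite{BEM}) states that every isomorphism between locally dense groups is conjugation by a homeomorphism.

This applies to a subgroup $H$ of finite index in $G^m$, for any branch group $G$. Indeed, let $C$ be a cone. Then $H_C$ has finite index in the group induced on $C$ by the stabilizer of $C$ in $G^m$, and the latter group is transitive on the subcones of each level. So the closures of the $H_C$-orbits partition $C$ into finitely many closed sets, which are therefore open.
\end{rem}

The next lemma is essentially in \cite{Neu} and \cite{Seg}.

\begin{lem}\label{neumann}
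Suppose that $|Y_n|\geq5$ for all $n$.
\begin{enumerate}
\item[\rm(a)] Let $D$ be a perfect subgroup of $\Aut(T)$ that fixes $L_1$ pointwise and has trivial sections at all letters outside a set $Z\subseteq Y_0$ with $|Z|\leq3$. Then $\langle\Alt(Y_0),D\rangle$ contains $x*(\delta|_y)$ for all $x,y\in Y_0$ and $\delta\in D$.
\item[\rm(b)] Let $G^{(n)}\leq\Aut(T^{(n)})$ be perfect groups with $G^{(n)}=G^{(n+1)}\wr\Alt(Y_n)$ for all $n$. Then $G=G^{(0)}$ is a just infinite branch group. For $v\in L_n$ we have $\rst_G(v)=v*G^{(n)}$, and $G/\rst_G(n)$ is the iterated wreath product of $\Alt(Y_{n-1}),\dots,\Alt(Y_0)$. Every subgroup of finite index contains some $\rst_G(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $y\in Z$, and choose $a\in\Alt(Y_0)$ with $ya=y$ and $Z\cap Za=\{y\}$. For $\delta,\varepsilon\in D$ we have $[\delta,\varepsilon^a]=y*[\delta|_y,\varepsilon|_y]$. The sections of $D$ at $y$ form a perfect group, so we obtain all elements $y*(\delta|_y)$. Now conjugate by $\Alt(Y_0)$.

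(b) Iterating the hypothesis gives the descriptions of $\rst_G(v)$ and $G/\rst_G(n)$, so $G$ is a branch group. By a theorem of Grigorchuk \cite[Theorem 4]{Gri}, each non-trivial normal subgroup of a branch group contains the derived subgroup of some $\rst_G(n)$. Here $\rst_G(n)$ is perfect, and the other assertions follow.
\end{proof}

To use this lemma we must replace arbitrary groups by perfect ones. Let $I$ be a finite set with $|I|\geq5$, fix $o\in I$, and for a group $\Lambda$ put
$$W_I(\Lambda)=\langle\,\Alt(I)^{o*\lambda}\mid\lambda\in\Lambda\,\rangle\leq\Lambda\wr\Alt(I).$$

\begin{lem}\label{W}
The group $W_I(\Lambda)$ is perfect and contains $(x*\lambda)(y*\lambda^{-1})$ for all $\lambda\in\Lambda$ and distinct $x,y\in I$. If $S$ generates $\Lambda$ and $1\in S=S^{-1}$, then $W_I(\Lambda)$ is generated by the groups $\Alt(I)^{o*s}$ with $s\in S$.
\end{lem}

\begin{proof}
The group is generated by perfect subgroups. We have $a^{-1}a^{o*\lambda}=(oa*\lambda^{-1})(o*\lambda)$ for $a\in\Alt(I)$, and $\Alt(I)$ is $2$-transitive. This proves the first statement.

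Let $H$ be generated by the groups $\Alt(I)^{o*s}$. By the same calculation, $H$ contains $(o*s)(y*s^{-1})$ for $s\in S$ and $y\neq o$. Let $a$ be a $3$-cycle and choose $y\neq o$ fixed by $a$. Then $y*s^{-1}$ commutes with $a$ and with $o*\Lambda$, so $(o*s)(y*s^{-1})$ conjugates $a^{o*\lambda}$ to $a^{o*(\lambda s)}$. By induction on word length, $a^{o*\lambda}\in H$ for all $\lambda$. Since the $3$-cycles generate $\Alt(I)$, we have $H=W_I(\Lambda)$.
\end{proof}

We now construct the groups of Theorem \ref{main}. Let $T$ be the tree over the alphabet $X=\{0,1\}^3\cup\{z\}$, and put $A=\Alt(X)$. We call the eight letters other than $z$ {\em digits}, and we fix two distinct digits $x_1,x_2$.

Let $\Omega=\ZZ^3\rtimes\SL_3(\ZZ)$ be the group of maps $u\mapsto uM+b$ of $\ZZ^3$ with $M\in\SL_3(\ZZ)$. It is finitely generated and perfect. It has no element of order $5$, because the fifth cyclotomic polynomial has degree $4$. Identify a word $u_0\dots u_{n-1}$ in digits with $\sum2^ju_j\in(\ZZ/2^n\ZZ)^3$. We let $\Omega$ act on $T$ by acting in this way on the longest prefix of a word that does not contain $z$, leaving the rest of the word unchanged. This action is faithful and preserves the positions of the letter $z$.

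Let $\omega\in\Omega$ be the map $u\mapsto uM+b$. Then $\omega|_z=1$. If $x$ is a digit and $xM+b=y+2c$ with $y$ a digit, then $\omega|_x$ is the map $u\mapsto uM+c$. So all sections of $\omega$ lie in $\Omega$. Since $\|c\|\leq\frac12\|b\|+\kappa$ with $\kappa$ depending only on $M$, there are only finitely many of them, as in \cite{BS}. Being perfect, $\Omega$ induces even permutations of $X$. Hence $\Omega$ is contained in
$$R=\Omega\wr A,$$
which is a finitely generated perfect group of finite-state automorphisms.

Let $F\leq\SL_3(\ZZ)\leq\Omega$ be a free group of finite rank, and let $\Lambda$ be a finitely generated subgroup of $F^3$. We index the three coordinates by the integers modulo $3$. The $j$th projection $\Lambda\to F$ induces a homomorphism $q_j$ from $W_X(\Lambda)$ to $F\wr A\leq R$. Put
$$D=R^3\times W_X(\Lambda),\qquad p_j\colon D\to R\times R,\quad(r_0,r_1,r_2,w)\mapsto(r_j,q_j(w)),$$
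and let $K_j=\ker p_j$. Then $D$ is finitely generated and perfect, and $K_0\cap K_1\cap K_2=1$.

For $\delta\in D$, define $\delta^{(j)}\in\Aut(T)$ recursively as follows. It fixes $L_1$, its section at $z$ is $\delta^{(j+1)}$, its sections at $x_1,x_2$ are the two components of $p_j(\delta)$, and its sections at the other letters are trivial. Each map $\delta\mapsto\delta^{(j)}$ is an injective homomorphism, and each $\delta^{(j)}$ is finite-state. Finally, put
$$G^{(j)}=\langle A,D^{(j)}\rangle\quad\hbox{and}\quad G(\Lambda)=G^{(0)}.$$

\begin{lem}\label{wreath}
We have $G^{(j)}=G^{(j+1)}\wr A$ for all $j$. Thus Lemma~{\rm\ref{neumann}(b)} applies to each $G^{(j)}$, and $G^{(j)}$ has no proper subgroup of index less than $9$.
\end{lem}

\begin{proof}
By Lemma \ref{neumann}(a), $G^{(j)}$ contains $x*D^{(j+1)}$ and $x*R$ for all $x\in X$. Since $A\leq R$, it contains $G^{(j+1)}\wr A$. Since $\Omega\leq R$, it also contains $\Omega\wr A=R$. This holds for every $j$, so the sections of $D^{(j)}$ on the first layer lie in $G^{(j+1)}$, and the reverse inclusion follows.

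The groups $G^{(j)}$ are generated by perfect subgroups, so Lemma \ref{neumann}(b) applies. It shows that every composition factor of a finite quotient of $G^{(j)}$ is $\Alt(9)$. Hence every homomorphism from $G^{(j)}$ to $\Sym(8)$ is trivial.
\end{proof}

In the next two lemmas $\wt\Lambda$ is a second finitely generated subgroup of $F^3$, and a tilde marks the objects associated with it. We write $G=G(\Lambda)$ and $\wt G=G(\wt\Lambda)$.

\begin{lem}\label{cones}
Suppose that $G^m$ and $\wt G^n$ are commensurable. Then there are a homeomorphism $f\colon m\partial T\to n\partial T$ and an integer $k$ such that, for each cone $C$ of level $k$, the set $Cf$ is a cone, of level $l(C)$ say, and $G^{(k)}$ is conjugate to $\wt G^{(l(C))}$ in $\Aut(T)$.
\end{lem}

\begin{proof}
By Remark \ref{rubin}, there are subgroups $H\leq G^m$ and $\wt H\leq\wt G^n$ of finite index and a homeomorphism $f$ with $f^{-1}Hf=\wt H$. Choose $N$ with $\rst_G(N)^m\leq H$ and $\rst_{\wt G}(N)^n\leq\wt H$. Choose $k\geq N$ so that $f$ maps each cone of level $k$ into a cone of level $N$.

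Let $C$ be a cone of level $j\geq k$ and put $U=Cf$. Then $H_C$ is a copy of $G^{(j)}$, and its orbits in $C$ are dense. So $\wt H_U=f^{-1}H_Cf$ has dense orbits in $U$ and has no proper subgroup of index less than $9$. Let $E$ be the smallest cone containing $U$. Then $U$ meets at least two of the nine maximal proper subcones of $E$, and $\wt H_U$ permutes transitively those that it meets. Therefore it meets all nine. Each of them is moved off itself by an element of $\wt H_U$, and so lies in $U$. Hence $U=E$.

Thus $f$ maps every cone of level at least $k$ to a cone. The only partition of a cone into nine cones is the partition into maximal proper subcones. So for $C$ of level $k$, the restriction of $f$ to $C$ is induced by an isomorphism of rooted trees. After prefixes are deleted, this becomes an automorphism of $T$, and $H_C$ and $\wt H_{Cf}$ become $G^{(k)}$ and $\wt G^{(l(C))}$.
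\end{proof}

Our invariants are the three groups
$$J_j(\Lambda)=D/K_jK_{j+1}.$$

\begin{lem}\label{invariant}
If $G^{(k)}$ and $\wt G^{(l)}$ are conjugate in $\Aut(T)$, then $J_{k+j}(\Lambda)\cong J_{l+j}(\wt\Lambda)$ for all $j$.
\end{lem}

\begin{proof}
Let $\xi=zzz\dots$, and call a ray {\em special} if all but finitely many of its letters are $z$. We claim that each $g\in G^{(k)}$ preserves the set of special rays and has the following properties:
\begin{enumerate}
\item[(1)] if $\eta$ is not special, then $g|_{\eta_n}\in\Omega$ for all large $n$;
\item[(2)] if $\eta$ is special, then there is $\delta\in D$ with $g|_{\eta_n}=\delta^{(k+n)}$ for all large $n$.
\end{enumerate}
These assertions pass to products, and they are clear for $g\in A$. Let $g\in D^{(k)}$. Then $g$ fixes $\xi$, and (2) holds at $\xi$. Any other ray $\eta$ has a prefix $z^rx$ with $x$ a digit. The section of $g$ at this prefix lies in $R$, so all later sections along $\eta$ lie in $\Omega$. This gives (1), and shows that $\eta g$ is special if and only if $\eta$ is. If $\eta$ is special then these sections are eventually trivial, so (2) holds with $\delta=1$. The claim follows.

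By (2), there is a surjective homomorphism $g\mapsto\delta$ from the stabilizer of $\xi$ in $G^{(k)}$ to $D$, and it identifies $D$ with the group of germs at $\xi$. Let $U_n$ be the set of rays that begin with $z^n$ but not with $z^{n+1}$. For large $n$, the element $g$ acts on $U_n$ through $p_{k+n}(\delta)$. Hence
$$\delta\in K_{k+j}\iff g\hbox{ acts trivially on $U_n$ for all large $n\equiv j$ (mod $3$)}.\eqno(\ast)$$
The corresponding statements hold for $\wt G^{(l)}$.

Now let $f\in\Aut(T)$ satisfy $f^{-1}G^{(k)}f=\wt G^{(l)}$. Choose $\delta\in D$ of order $5$. Then $f^{-1}\delta^{(k)}f$ fixes $\xi f$, and all of its sections along this ray have order $5$. They do not lie in $\Omega$, so $\xi f$ is special by (1). By Lemma \ref{wreath}, for each $n$ the elements of $\wt G^{(l)}$ with trivial sections on $L_n$ act transitively on $L_n$. So some $h\in\wt G^{(l)}$ takes $\xi f$ to $\xi$. Replacing $f$ by $fh$, we may assume that $f$ fixes $\xi$, and hence preserves each $U_n$. Conjugation by $f$ now induces an isomorphism $D\to\wt D$ of groups of germs. By $(\ast)$, it takes $K_{k+j}$ to $\wt K_{l+j}$ for each $j$.
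\end{proof}

We calculate these invariants for fibre products. Let $Q=F/N$, where $N$ is the normal closure of a finite set $\Sigma$, and put
$$\Lambda(Q)=\{(u_0,u_1,u_2)\in F^3\mid u_0N=u_1N\}.$$
As in \cite{Mih}, this group is generated by the elements $(s,s,1)$ and $(1,1,s)$, with $s$ in a basis of $F$, together with the elements $(\sigma,1,1)$ with $\sigma\in\Sigma$.

\begin{lem}\label{calculation}
For $\Lambda=\Lambda(Q)$, the groups $J_1(\Lambda)$ and $J_2(\Lambda)$ are finite. The group $J_0(\Lambda)$ is finite if $Q$ is trivial, and infinite if $Q$ is infinite.
\end{lem}

\begin{proof}
Let $\Lambda_j$ be the kernel of the $j$th projection of $\Lambda$. We have $\Lambda=\Lambda_j\Lambda_{j+1}$ for $j=1,2$, and also for $j=0$ if $Q=1$. Suppose that this equation holds. Write $\lambda\in\Lambda$ as $\alpha\beta$ with $\alpha\in\Lambda_j$ and $\beta\in\Lambda_{j+1}$, and let $a\in A$. The elements $a^{o*\lambda}$ and $a^{o*\alpha}$ of $W_X(\Lambda)$ are congruent modulo $K_{j+1}$, while $a^{o*\alpha}$ and $a$ are congruent modulo $K_j$. Since also $R^3\leq K_jK_{j+1}$, the group $J_j(\Lambda)$ is an image of $A$.

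Suppose that $Q$ is infinite. The composites of $q_0$ and $q_1$ with the map $F\wr A\to Q\wr A$ coincide. Extending this homomorphism trivially over $R^3$, we obtain a homomorphism $D\to Q\wr A$ that kills both $K_0$ and $K_1$. Its image is $W_X(Q)$, which is infinite by Lemma \ref{W}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
We use the Adian--Rabin theorem in the following form (see \cite[Section 3]{Mil}). There are a free group $F$ of finite rank and a recursive sequence of finite sets $\Sigma_i\subseteq F$, for $i\geq1$, such that each group $Q_i=F/\langle\Sigma_i^F\rangle$ is trivial or infinite, and the set of $i$ with $Q_i=1$ is not recursive. Fix an embedding of $F$ in $\SL_3(\ZZ)$. Let $Q_0$ be the trivial quotient of $F$, and put $G_i=G(\Lambda(Q_i))$.

From $\Sigma_i$ we can write down generators of $\Lambda(Q_i)$, then generators of $D$ by Lemma \ref{W}, and then automata for generators of $G_i$. Since $\Lambda(Q_i)\leq F^3=\Lambda(Q_0)$, we have $G_i\leq G_0$. By Lemmas \ref{wreath} and \ref{neumann}(b), each $G_i$ is a just infinite branch group whose profinite completion is its closure in $\Aut(T)$. This closure is the infinitely iterated wreath product of copies of $A$, whatever the value of $i$. This proves (a).

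If $Q_i=1$ then $G_i=G_0$. Suppose that $Q_i$ is infinite. By Lemma \ref{calculation}, one of the groups $J_j(\Lambda(Q_i))$ is infinite, whereas all of the groups $J_j(\Lambda(Q_0))$ are finite. By Lemmas \ref{cones} and \ref{invariant}, no power $G_i^m$ is commensurable with a power $G_0^n$; in particular $G_i\neq G_0$. This proves (b) and (c).
\end{proof}

For Theorem \ref{universal} we use unbounded alphabets, built from the characteristic finite quotients of the given group.

\begin{proof}[Proof of Theorem {\rm\ref{universal}}]
Let $N_n$ be the intersection of the subgroups of index at most $n+1$ in $\Lambda$. Let $I=\{1,\dots,5\}$ and $E=\{e_1,\dots,e_4\}$, and put
$$Y=(\Lambda\times I)\sqcup E,\qquad Y_n=(\Lambda/N_n\times I)\sqcup E.$$
We call the sets $\Lambda\times\{i\}$ and $\Lambda/N_n\times\{i\}$ {\em fibres}. The group $W=W_I(\Lambda)$ acts on $Y$ and on $Y_n$: it fixes $E$, its base coordinates act on the fibres by right multiplication, and $\Alt(I)$ permutes the fibres. By Lemma \ref{W} it is transitive outside $E$. Let $V=\Alt(5)$ act on $Y$ and on $Y_n$ by permuting the five points of $E\cup\{(1,1)\}$.

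The free product $P$ of $W$ and $V$ is finitely generated and perfect. In each of these actions its image contains all $3$-cycles $(e_1\,e_2\,y)$. Hence $P$ induces $\Alt(Y_n)$ on $Y_n$, and its image $\bar P$ in $\Sym(Y)$ contains the finitary alternating group $\Alt(Y)$. Each non-trivial element of $W$ moves every point of some fibre of $Y$, and the fibres are infinite. Therefore $\bar P=\Alt(Y)\rtimes W$.

We claim that $u\in P$ acts trivially on $Y$ if and only if it acts trivially on $Y_n$ for all large $n$. Write $u=cw$, where $w\in W$ and $c$ is a product of conjugates $v_t^{w_t}$ with $v_t\in V$ and $w_t\in W$. Let $\Phi$ be the union of the finitely many sets $(E\cup\{(1,1)\})w_t$. For large $n$, the natural map $Y\to Y_n$ is injective on $\Phi$. Then $c$ acts on the image of $\Phi$ as it does on $\Phi$, and it fixes all other points of $Y$ and of $Y_n$. This proves the claim when $w=1$. If $w\neq1$, then $w$ moves more than $|\Phi|$ points of $Y$, and of $Y_n$ for all large $n$. So $u$ acts non-trivially on all of these sets, and the claim holds in this case too.

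Let $T$ be the tree with alphabets $Y_0,Y_1,\dots$. For $u\in P$, let $u^{(n)}\in\Aut(T^{(n)})$ fix the first layer and have the following sections there: $u^{(n+1)}$ at $e_1$, the permutation of $Y_{n+1}$ induced by $u$ at $e_2$, and $1$ elsewhere. Put
$$B^{(n)}=\langle\Alt(Y_n),P^{(n)}\rangle\quad\hbox{and}\quad B(\Lambda)=B^{(0)}.$$
Lemma \ref{neumann}(a) gives $B^{(n)}=B^{(n+1)}\wr\Alt(Y_n)$. So $B(\Lambda)$ is a finitely generated just infinite branch group, by Lemma \ref{neumann}(b). The construction is canonical, so (i) implies (ii). Clearly (ii) implies (iii).

To prove that (iii) implies (i), we find the groups of germs of a subgroup $H$ of finite index in $B(\Lambda)$. Let $g\in B(\Lambda)$ and let $\eta$ be a ray. Checking on generators, we see that $g$ changes only finitely many letters of $\eta$. We also see that $g|_{\eta_n}=1$ for all large $n$, unless $\eta$ ends in $e_1e_1\dots$. In the latter case there is $u\in P$ with $g|_{\eta_n}=u^{(n)}$ for all large $n$. Every $u$ arises from an element of $H$ fixing $\eta$, since $H$ contains $\eta_n*u^{(n)}$ for large $n$. By the claim, the non-trivial groups of germs of $H$ are therefore isomorphic to $\bar P$, and such groups occur.

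Now assume (iii), and mark the objects associated with $\wt\Lambda$ by a tilde. By Remark \ref{rubin}, there is an isomorphism
$$\Alt(Y)\rtimes W\longrightarrow\Alt(\wt Y)\rtimes\wt W.$$
The group $\Alt(Y)$ is simple and has trivial centralizer in $\Sym(Y)$, so it is the unique minimal normal subgroup on the left; similarly on the right. Every isomorphism between infinite finitary alternating groups is induced by a bijection of the underlying sets \cite[Section 8.2]{DM}. Because the centralizers are trivial, our isomorphism is itself conjugation by a bijection $\beta\colon Y\to\wt Y$. It induces an isomorphism $\theta\colon W\to\wt W$ such that, for each $w\in W$, the permutations $\beta^{-1}w\beta$ and $\theta(w)$ agree outside a finite set.

Let $S$ be the pointwise stabilizer in $W$ of the fibre $\Lambda\times\{1\}$. Infinitely many points of this fibre are mapped by $\beta$ into a single fibre of $\wt Y$; let $\wt S$ be the pointwise stabilizer of that fibre in $\wt W$. An element of $W$ or $\wt W$ that fixes one point of a fibre fixes all of its points. Hence $\theta(S)=\wt S$.

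The group $S$ contains $\Alt(\{2,3,4,5\})$, so its fixed points in $\Lambda\times I$ are exactly the points of $\Lambda\times\{1\}$. Thus ${\rm N}_W(S)$ is the setwise stabilizer of this fibre. By Lemma \ref{W}, it induces on the fibre the regular action of $\Lambda$. The same reasoning applies to $\wt S$, and so
$$\Lambda\cong{\rm N}_W(S)/S\cong{\rm N}_{\wt W}(\wt S)/\wt S\cong\wt\Lambda.$$
This proves (i).
\end{proof}

\section{An application: direct powers}\label{application}

In this section we write $G\sim H$ when $G$ and $H$ are commensurable. We show first that the commensurabilities among the direct powers of a branch group always follow a simple pattern.

\begin{thm}\label{period}
For every branch group $G$ there is a unique integer $e\geq0$ such that, for all $m,n\geq1$, we have $G^m\sim G^n$ if and only if $m-n$ is a multiple of $e$.
\end{thm}

\begin{proof}
Uniqueness is clear. If no two distinct powers are commensurable, take $e=0$. So suppose that $G^m\sim G^n$ with $m<n$.

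Let $\mu$ be the measure on finite unions of copies of $\partial T$ that gives mass $1/|L_k|$ to each cone of level $k$. Suppose that $U\subseteq t\partial T$ is a union of $r\geq1$ cones of level $k$. Then $(G^t)_U$ meets $\rst_G(k)^t$ in a subgroup of finite index isomorphic to $\rst_G(v)^r$, where $v\in L_k$. So the commensurability class of $(G^t)_U$ depends only on $\mu(U)$. Denote it by $[\mu(U)]$. Then $[a+b]=[a]\times[b]$, and $[t]$ is the class of $G^t$ for each positive integer $t$.

By Remark \ref{rubin}, a homeomorphism $f\colon m\partial T\to n\partial T$ conjugates a subgroup of finite index in $G^m$ to one in $G^n$. Hence $[\mu(U)]=[\mu(Uf)]$ for each non-empty clopen set $U$. Since $m<n$, one of the $m$ copies of $\partial T$ has an image of measure $1+c$, where $c$ is positive and rational. Thus $[1]=[1+c]$, and so $[1]=[1+jc]$ for all $j\geq0$. Taking $jc$ to be a positive integer, we see that $G$ is commensurable with a proper power of itself.

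Let $e$ be the least positive integer with $G\sim G^{1+e}$. Powers whose exponents are congruent modulo $e$ are then commensurable. Conversely, suppose that $G^a\sim G^{a+b}$ with $a,b\geq1$, and let $r$ be the remainder of $b$ modulo $e$. Choosing $j$ with $1+je\geq a$, we obtain
$$G\sim G^{1+je}\sim G^{1+je+b}\sim G^{1+r}.$$
By the minimality of $e$ we have $r=0$.
\end{proof}

\noindent{\bf Definition.} The integer $e$ in Theorem \ref{period} is the {\em period} $e(G)$ of $G$. \medskip

For the groups in Theorem \ref{GW}, the period is a multiple of $p-1$. For example, the Gupta--Sidki $3$-group has period $2$, by \cite{GW}. Our last result shows that there is no general procedure for finding the period, even when there are known to be only two possibilities.

\begin{cor}\label{uncomputable}
For the groups $G_i$ of Theorem {\rm\ref{main}}, we have $e(G_i)=8$ if $G_i=G_0$, and $e(G_i)=728$ otherwise. Hence no algorithm decides whether $G_i$ is commensurable with $G_i^9$.
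\end{cor}

\begin{proof}
By Lemma \ref{wreath}, each $G_i$ has a subgroup of finite index isomorphic to $G_i^{729}$. When $\Lambda=F^3$, the construction is invariant under cyclic permutation of the three coordinates, so that $G^{(0)}=G^{(1)}$. Hence $G_0\sim G_0^9$.

Suppose that $G_i^m\sim G_i^n$, and take $k$ and $l(C)$ as in Lemma \ref{cones}. Choose $t$ with $3t\geq k$ and $3t\geq l(C)$ for all $C$. Counting the cones of level $3t$ in $m\partial T$ and in $n\partial T$, we find that
$$9^{3t}m=\sum_C9^{3t-k}\quad\hbox{and}\quad9^{3t}n=\sum_C9^{3t-l(C)},$$
where $C$ runs over the cones of level $k$ in $m\partial T$. So $m\equiv n\pmod8$, and it follows that $e(G_0)=8$.

If $G_i\neq G_0$, then $J_j(\Lambda(Q_i))$ is infinite exactly when $j\equiv0\pmod3$, by Lemma \ref{calculation}. Lemma \ref{invariant} then gives $l(C)\equiv k\pmod3$ for every $C$. Since $9^3\equiv1\pmod{728}$, the two sums are congruent modulo $728$. Therefore $m\equiv n\pmod{728}$, and $e(G_i)=728$. The last assertion follows from Theorem \ref{main}(c).
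\end{proof}

All of the groups $G_i$ have the same profinite completion. Thus {\em the finite quotients of a just infinite branch group do not determine which of its direct powers are commensurable with it.}

\end{document}
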